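# Well-posedness of curve shortening flow for arbitrary proper plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly embedded curve in the plane has a uniformly proper evolution by curve shortening flow, and that the evolution is unique if and only if the curve has Lebesgue measure zero. Nothing is assumed at infinity. This settles the uniqueness conjecture for curve shortening flow in the Euclidean plane. The unique solution depends continuously on its initial data, obeys the comparison principle, and exists exactly until time $A/\pi$, where $A\in(0,\infty]$ is the area of the smaller side. As an application, the Harnack inequality of Sobnack and Topping holds with no hypothesis on the ends.

## 1. Introduction

A *proper curve* is a proper injective continuous map $\gamma_0:\mathbb R\to\mathbb R^2$. It is a Jordan curve through $\infty$, with a left side $\Omega_0^+$ and a right side $\Omega_0^-$. We write $|\cdot|$ for area and set
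$$A(\gamma_0)=\min\{|\Omega_0^+|,|\Omega_0^-|\}\in(0,\infty].$$
The curve is *null* if its image has area zero. All smooth or locally rectifiable curves are null.

We write $\gamma_0^j\to\gamma_0$ for uniform convergence in the spherical metric. Equivalently, the convergence is locally uniform and $\inf_j|\gamma^j_0(u)|\to\infty$ as $|u|\to\infty$.

A *proper flow* (a uniformly proper solution, in the language of [P, ST2]) is a continuous map $\gamma(u,t)$ on $\mathbb R\times[0,T)$ or $\mathbb R\times[0,T]$ with the following properties:

- it is proper over compact time intervals;
- each $\gamma(\cdot,t)$ is injective;
- for $t>0$ it is smooth, $\gamma_u\ne0$, and $\gamma_t^\perp=\vec\kappa$.

Its image and sides at time $t$ are denoted $\Gamma_t$ and $\Omega_t^\pm$.

### Previous results

Ecker and Huisken [EH] constructed flows from locally Lipschitz entire graphs. Chou and Zhu [CZ] proved existence for all time for regular proper curves with $A=\infty$. Their work also gives a solution living until time $A/\pi$ when $A$ and the total curvature are finite; see the account in [BBF].

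Uniqueness was known only under restrictions on the behaviour at infinity, such as graphicality [CZ, DS], convexity [DS, BLL] or bounded curvature [CY]. Some restriction on the class of solutions is necessary, because a cusp can close up at infinity and retract [I, P, BR]. Peachey [P] introduced uniformly proper solutions for this reason. He recorded the following as a well-known conjecture, and showed that its analogue fails for a certain complete non-flat metric.

> **Conjecture** [P, Conjecture 1.5]. Two uniformly proper curve shortening flows in the Euclidean plane with the same initial data have the same images.

For closed Jordan curves, Lauer [L] showed that the level set flow fattens exactly when the curve has positive area, and he solved the parametrised Cauchy problem for curves of finite length. Sobnack and Topping [ST2] proved a Harnack inequality without convexity for curves whose ends are radial rays.

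### New results

**Theorem 1 (Uniqueness).** *Let $\gamma_0$ be a null proper curve. Any two proper flows starting from $\gamma_0$ have the same images as long as both are defined. Moreover $|\Omega_t^\pm|=|\Omega_0^\pm|-\pi t$.*

**Theorem 2 (Existence and well-posedness).** *Let $\gamma_0$ be a proper curve and $A=A(\gamma_0)$.*

*(a) There is a proper flow starting from $\gamma_0$. If $\gamma_0$ is not null, there are two whose images differ for all small $t>0$.*

*(b) If $\gamma_0$ is null, its flow exists on $[0,A/\pi)$ and no longer. If $A<\infty$, then $\Gamma_t$ leaves every compact set as $t\uparrow A/\pi$.*

*(c) If $\gamma_0^j\to\gamma_0$ and all these curves are null, then $\liminf A(\gamma_0^j)\ge A$. The images of the flows converge locally smoothly, with multiplicity one, on $\mathbb R^2\times(0,A/\pi)$.*

*(d) If $\gamma_0,\tilde\gamma_0$ are null and $\Omega_0^+\subset\tilde\Omega_0^+$, then $\Omega_t^+\subset\tilde\Omega_t^+$ while both flows exist.*

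So the conjecture holds for every smooth initial curve, and zero area is exactly the condition needed for a rough one. The picture parallels the well-posedness theory of instantaneously complete Ricci flow on surfaces [T].

Following [ST2], let $\mathcal A(v,w,t)=\frac12\int_v^w\det(\gamma_u,\gamma)\,du$ be the swept area. Let $\Psi(v,w,t)$ be the anticlockwise turning of the tangent from $v$ to $w$.

**Corollary 3 (Harnack inequality with arbitrary ends).** *Let $\gamma_0$ be a smooth regular proper curve with $\mathcal A_-\le\mathcal A(v,w,0)\le\mathcal A_+$ for all $v\le w$, where either bound may be infinite. Then every proper flow from $\gamma_0$ satisfies $\mathcal A_-\le\mathcal A-t\Psi\le\mathcal A_+$ for all $v\le w$ and $t>0$.*

### Method

As in [ST1, ST2], the basic quantity is area, whose rate of change is an angle. We enclose a long arc of $\gamma_0$ in a dumbbell consisting of two distant reservoirs joined by a neck of tiny area. Near the origin, every solution is trapped in the evolving dumbbell.

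The dumbbell loses area at rate $2\pi$. Our main estimate (Section 3) shows that each reservoir loses area at rate at most $\pi+o(1)$, whatever its shape. So almost no area reaches the middle of the neck, and the solutions coincide. The proof of this estimate is a viscosity argument in the spirit of isoperimetric profile comparison [AB].

Existence follows from a local three-point estimate (Section 5). It is related to Huisken's distance comparison [H2], but it requires no initial regularity.

## 2. Preliminaries

A *disc* is the interior of a smooth Jordan curve, and $B_R=\{|x|<R\}$. Besides standard parabolic theory and plane topology, we use the following results.

* A disc $D$ evolves through discs $D(t)$ of area $|D|-2\pi t$ until this area vanishes [GH, G].
* A locally Lipschitz embedded proper curve whose ends are radial rays is the initial curve of a proper flow on $[0,\infty)$. The flow is smooth down to $t=0$ if the curve is smooth. See [Po], [H2, Theorem 2.5], [CZ], and the discussion after Definition 1.2 in [ST2].
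* Local curvature bounds give interior bounds on all derivatives [EH], and time slices are real analytic for $t>0$ [F].
* Huisken's monotonicity formula [H1].

Fix $T<\infty$. Call a disc *large* if its area exceeds $2\pi T$, so that it survives on $[0,T]$.

The avoidance principle holds between a closed flow and a closed or proper flow. In particular, comparison with circles shows that $\Gamma_t$ lies within distance $\sqrt{2t}$ of $\Gamma_0$.

A proper flow is a continuous family of Jordan curves in $S^2$, so the sets $\{(x,t):x\in\Omega_t^\pm\}$ are relatively open. Since they have connected slices, each contains the graph of a continuous path $z(t)$. The same holds for flowing discs.

By the Riemann mapping theorem, a simply connected domain is exhausted by discs. Likewise, a compact connected set with connected complement has arbitrarily small disc neighbourhoods.

Along a flow, $\partial_t$ denotes the normal time derivative, $s$ arclength and $\tau$ the unit tangent. For an ambient function $f(x,t)$,
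$$(\partial_t-\partial_s^2)f=f_t-\nabla^2f(\tau,\tau).$$
Thus
$$\rho(x,t)=|x|^2+2t$$
solves the heat equation on every flow. The round discs $B(c,t)=\{x:\rho(x,t)<c\}$ move by curve shortening.

**Lemma 4 (Trapping).** *Let $\gamma$ be a proper flow on $[0,T]$, and let $N,Z_1,\dots,Z_k$ be large discs with $\overline{Z_i}\subset N$. Suppose an interval $I$ satisfies $\gamma_0^{-1}(\bigcup Z_i)\subset I$ and $\gamma_0(I)\subset N$. If $u_1<u_2$ and $\gamma(u_1,t_0),\gamma(u_2,t_0)\in\bigcup Z_i(t_0)$, then $\gamma([u_1,u_2],t_0)\subset N(t_0)$.*

*Proof.* Assume $t_0>0$ and work in the strip $\mathbb R\times[0,t_0]$.

We first show that every component $V$ of the bounded, relatively open set $\{(u,t):\gamma(u,t)\in Z_i(t)\}$ meets $\{t=0\}$. Suppose not, and let $t_1=\inf_Vt$. Let $\delta$ be the signed distance to $\partial Z_i(t)$, positive inside, and put $w=\delta\circ\gamma$. Then $w$ vanishes on $\overline V\setminus V$, which contains $\overline V\cap\{t=t_1\}$. So for $t_2>t_1$ close to $t_1$, the image of $\overline V\cap\{t\le t_2\}$ lies in a collar where $\delta$ is smooth.

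At a positive maximum of $e^{-Kt}w$ on this set we have $\tau\perp\nabla\delta$, and therefore
$$Kw\le(\partial_t-\partial_s^2)w=\delta_t-\Delta\delta\le Cw.$$
The last inequality holds because $\delta_t=\Delta\delta$ on $\{\delta=0\}$. Taking $K>C$ gives a contradiction.

Hence $(u_1,t_0)$ and $(u_2,t_0)$ are joined, through $I\times\{0\}$, by a path in the strip along which $\gamma\in N(t)$. Let $u_1<u<u_2$ with $(u,t_0)$ not on the path. Its component $V'$ in the complement of the path is bounded and misses $\{t=0\}$. If $\gamma$ left $N(t)$ somewhere on $\overline{V'}$, an earliest such point would be a first touching from inside, at a point of $V'$. The strong maximum principle excludes this. ∎

**Lemma 5.** *Let $N$ be a large disc, $x_0\notin\overline{N(t_0)}$ and $\rho(x_0,t_0)+t_0<c$. Then $(x_0,t_0)$ can be joined to $\{t=0\}$ by a path in*
$$O=\{(x,t):0\le t\le t_0,\ x\notin\overline{N(t)},\ \rho+t<c\}.$$

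*Proof.* Let $V$ be the component of $(x_0,t_0)$ in $O$, and let $(x_1,t_1)$ minimise $\rho+t$ on $\overline V$. The set $O$ meets a suitable small neighbourhood of $(x_1,t_1)$ in a connected set, which must lie in $V$. So we are done if $t_1=0$.

If $t_1>0$, then $x_1\in\partial N(t_1)$, since otherwise we could decrease $t$. The restriction of $\rho+t$ to $\partial N(t)$, $t\le t_1$, then has a local minimum. This contradicts $(\partial_t-\partial_s^2)(\rho+t)=1$. ∎

## 3. The area estimate

**Proposition 6.** *Let $\Lambda>2T$ and $J=[\Lambda,3\Lambda]$. For $t\in[0,T]$ and $c\in J$, assume one of the following:*

*(I) $N(t)$ is a side of a proper flow, and $U(c,t)=\{x:\rho(x,t)<c\}$;*

*(O) $N(t)$ is the flow of a large disc, and $U(c,t)=\{x:\rho(x,t)>c\}$.*

*Suppose each $\partial N(t)$ meets both $\{\rho<\Lambda\}$ and $\{\rho>3\Lambda\}$. Let $z(t)$ be a continuous path lying in $P(c,t):=N(t)\cap U(c,t)$ for all $c\in J$. Let $Q(c,t)$ be the component of $P(c,t)$ containing $z(t)$. Put $a(c,t)=|Q(c,t)|$ and $a_0=\min_Ja(\cdot,0)$. Then*
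$$a(2\Lambda,t)\ge a_0-\pi t-\frac{24\pi T^2}{\Lambda}\qquad(0\le t\le T).$$

*Proof.* The function $a$ is finite and monotone in $c$. It is lower semicontinuous, because compact connected subsets of $Q$ persist under small changes of $(c,t)$.

**Step 1: the shape of $Q$.** Fix $c_0\in J$ and $t_0>0$, and omit these arguments. By analyticity, $\partial N$ meets the circle $\partial U$ in finitely many points. By hypothesis there are at least two. The union of the two curves is therefore a 2-connected graph in $S^2$, and its face $Q$ is a bounded Jordan domain.

Call the points of $\partial Q\cap\partial N\cap\partial U$ *vertices*. There are at least two. Let $\omega_i\in[0,\pi]$ be their exterior angles. A vertex is a *corner* if $0<\omega_i<\pi$, *flat* if $\omega_i=0$, and a *cusp* if $\omega_i=\pi$.

Near a vertex use coordinates $(\vartheta,y)$. Here $\vartheta$ is the polar angle, normalised to vanish at the vertex, and $y=\pm(c_0-\rho)/2$, with the sign chosen so that $U(c_0,t)=\{y>0\}$. The area element is $d\vartheta\,dy$. At a flat vertex or cusp, $\partial N(t)$ is a graph $y=g(\vartheta,t)$ with
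$$g(\vartheta,t_0)=b\vartheta^k+O(\vartheta^{k+1}),\qquad b\neq0,\ k\ge2.$$
Locally $N=\{y>g\}$ at a flat vertex, and $N=\{y<g\}$ at a cusp.

Call a cusp with $k$ even a *pinch*. At a pinch, $P$ consists locally of two horns. Since $\partial Q$ is a Jordan curve, exactly one of them lies in $Q$, say the one with $\vartheta>0$.

These local models show that $\overline N\cap\overline U$ coincides with $\overline Q$ near every point of $\overline Q$ other than a pinch. So there is a bounded open set $V\supset Q$ such that:

- $\overline V\cap\overline N\cap\overline U=\overline Q$;
- $\partial V\cap\overline Q$ is the set of pinches;
- $V=\{\vartheta>0\}$ near each pinch.

**Step 2: variation in $t$.** We claim that, as $h\downarrow0$,
$$a(c_0,t_0-h)\le a(c_0,t_0)+\Big(2\pi-\sum\omega_i\Big)h+o(h).\tag{1}$$

Both curves move by curvature. Balls of radius $\eta$ about the vertices contribute only $O(\eta h)$ to any change of area. So $t\mapsto|V\cap P(c_0,t)|$ has derivative $-\int_{\partial Q}\kappa\,ds$ at $t_0$. By Gauss–Bonnet this equals $\sum\omega_i-2\pi$. It remains to check that, for $t=t_0-h$, only area $o(h)$ of $Q(c_0,t)$ lies outside $V$.

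For small $h$, the set $P(c_0,t)$ can meet $\partial V$ only near the pinches. At a pinch fix a small $\eta$, so that $g(\pm\eta,\cdot)>0$ at times near $t_0$. The function $y$ solves the heat equation on $\partial N(t)$, and $g(0,t_0)=0$. By the minimum principle, $g(\vartheta_h,t)\le0$ for some $|\vartheta_h|<\eta$.

Then $g(\vartheta_h,t_0)=O(h)$, so $\vartheta_h\to0$. Since $g(\cdot,t_0)$ is monotone on each side of $0$, we also have $g(\cdot,t)=O(h)$ between $0$ and $\vartheta_h$.

Near each pinch, move the boundary of $V$ from $\{\vartheta=0\}$ to $\{\vartheta=\vartheta_h\}$. This changes $|V\cap P(c_0,t)|$ by $o(h)$. The new boundary misses $P(c_0,t)$, so the new set contains $Q(c_0,t)$. This proves (1).

By (1), for $\varepsilon>0$ the lower semicontinuous function $a(c,t)+(2\pi+\varepsilon)t$ can attain its minimum over an interval $[0,t_1]$ only at $t=0$. Hence
$$a(c,t)\ge a_0-2\pi t.\tag{2}$$

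**Step 3: variation in $c$.** Suppose that $Q$ has no cusps, that $c_0$ is interior to $J$, and that $a(\cdot,t_0)-\varphi$ has a local minimum at $c_0$ for a smooth function $\varphi$. We claim that all vertices are corners and that
$$\varphi''(c_0)\le-\frac1{4r^2}\sum\cot\omega_i,\qquad r^2=c_0-2t_0.\tag{3}$$

Put $\xi=\pm(c-c_0)/2$, so that $U(c,t_0)=\{y>-\xi\}$. There are no pinches, so for small $\xi$ we have
$$\tilde a(\xi):=|V\cap P(c,t_0)|\ge a(c,t_0),$$
with equality at $\xi=0$. Thus $\tilde a-\varphi$ also has a local minimum there.

The derivative $\tilde a'(\xi)$ is the angular measure of $V\cap N\cap\{y=-\xi\}$. The difference $\tilde a'(\xi)-\tilde a'(0)$ is a sum of contributions from the vertices.

- A corner contributes $-\xi r^{-2}\cot\omega_i+O(\xi^2)$.
- A flat vertex contributes $\operatorname{meas}\{g<-\xi\}-\operatorname{meas}\{g<0\}$. This tends to zero with $\xi$, and is either zero or of sign opposite to $\xi$. On at least one side of $\xi=0$, its size is at least a constant times $|\xi|^{1/2}$.

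A flat vertex would therefore give $\tilde a(\xi)\le\tilde a(0)+\tilde a'(0)\xi-c'|\xi|^{3/2}$ on one side, with $c'>0$. That is incompatible with touching from below by a smooth function. So all vertices are corners, and (3) is the second derivative test.

**Step 4: a barrier.** Let
$$\varphi(c,t)=a_0-\pi t-\frac{\pi T}{\Lambda^2}\big[(c-2\Lambda)^2+24\Lambda t\big],\qquad\delta=\frac{24\pi T}\Lambda.$$
We have $a\ge\varphi$ at $t=0$ and, by (2), at $c=\Lambda$ and $c=3\Lambda$. Suppose $a-\varphi$ has a negative minimum, at $(c_0,t_0)$.

Since $\varphi_t=-\pi-\delta$, inequality (1) gives $\sum\omega_i\le\pi-\delta$. In particular there are no cusps, and Step 3 applies. Let $\omega_1$ be the largest angle. The others are acute and $\cot'\le-1$, so
$$\sum\cot\omega_i\ge\cot\omega_2-\cot(\pi-\omega_1)\ge\pi-\omega_1-\omega_2\ge\delta.$$
As $r^2<3\Lambda$, inequality (3) yields
$$\varphi_{cc}<-\frac{\delta}{12\Lambda}=-\frac{2\pi T}{\Lambda^2}=\varphi_{cc},$$
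a contradiction. Hence $a\ge\varphi$, and we evaluate at $c=2\Lambda$. ∎

## 4. Proof of Theorem 1

Let $\gamma,\tilde\gamma$ be proper flows on $[0,T]$ starting from the null curve $\gamma_0$.

**Step 1: the lower area bound.** Apply Proposition 6(I) to a side of either flow, with a fixed path $z(t)$. The hypotheses hold for all large $\Lambda$, and $a_0$ tends to the initial area of that side as $\Lambda\to\infty$. Hence
$$|\Omega_t^\pm|,\ |\tilde\Omega_t^\pm|\ \ge\ |\Omega_0^\pm|-\pi t.\tag{4}$$

At least one side has infinite area, say $\Omega_0^-$. We distinguish two cases:
$$\text{Case 1: }|\Omega_0^+|=\infty,\qquad\qquad\text{Case 2: }|\Omega_0^+|=A<\infty.$$
The discs $Y^+,S_i^+,W^+$ below are used only in Case 1.

**Step 2: the dumbbell.** Choose large discs $Y^\pm$ with closures in $\Omega_0^\pm$. Let $\Lambda>2T$ be any number so large that $B(\Lambda,t)$ contains $Y^\pm(t)$ and $\gamma(0,t)$ for all $t\le T$.

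By the Schoenflies theorem, $\gamma_0$ extends to a homeomorphism $\Phi:\mathbb C\to\mathbb R^2$ taking the upper and lower half-planes $H^\pm$ to $\Omega_0^\pm$. Choose successively $r_1<r_2<r_3<r_4$ so that $\overline{B(3\Lambda,0)}\subset\Phi(\{|w|<r_1\})$, and so that there are large discs $S_1^\pm,S_2^\pm$ with
$$\overline{S_1^\pm}\subset\Phi(H^\pm\cap\{r_1<|w|<r_2\}),\qquad\overline{S_2^\pm}\subset\Phi(H^\pm\cap\{r_3<|w|<r_4\}).$$
Define
$$E_1=\{r_1<|w|<r_2,\ |\arg w|<\pi-\varepsilon\},\qquad E_2=\{r_3<|w|<r_4,\ |\arg(-w)|<\pi-\varepsilon\},$$
$$F^\pm=H^\pm\cap\{r_1<|w|<r_4\},\qquad I=[-r_4,r_2],$$
with $\varepsilon>0$ so small that $\Phi(E_i)\supset\overline{S_i^\pm}$.

We now define the reservoirs $K_i$ and a compact set $X$.

* In Case 1 there are two reservoirs, $K_1=\Phi(E_1)$ and $K_2=\Phi(E_2)$. Put $X=\overline{K_1}\cup\overline{K_2}\cup\gamma_0(I)$. This is two disjoint closed topological discs joined by an arc, and $|X|=|\overline{K_1}|+|\overline{K_2}|$.
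* In Case 2 there is one reservoir, $K_1=\Phi(E_1\cup F^+\cup E_2)$. Put $X=\overline{K_1}\cup\Phi(\overline{H^+}\cap\{|w|\le r_1\})$. This is a closed topological disc, and $|X|\le|\overline{K_1}|+A$.

Both area statements use that $\gamma_0$ is null. In both cases the reservoirs are simply connected, $\gamma_0^{-1}(K_i)\subset I$, and $\gamma_0(I)\subset X$.

Choose the following large discs:

- $N\supset X$, with $|N|<|X|+1/\Lambda$ and $\overline N\cap\overline{Y^\pm}=\emptyset$;
- for each reservoir, $Z_i\Subset K_i$ containing the closures of those discs $S_1^\pm,S_2^\pm$ that lie in $K_i$;
- $W^\pm\Subset\Phi(F^\pm)$ containing $\overline{S_1^\pm}\cup\overline{S_2^\pm}$.

Let all these discs flow. By avoidance, the inclusion and disjointness relations among them and the round discs $B(c,t)$ persist. Both $\gamma$ and $\tilde\gamma$ avoid $W^\pm(t)$ and $Y^\pm(t)$.

**Step 3: both flows are trapped.** We claim that
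$$(\Gamma_t\cup\tilde\Gamma_t)\cap B(3\Lambda,t)\subset N(t).\tag{5}$$

Choose points $s_i^\pm(t)\in S_i^\pm(t)$ depending continuously on $t$, and form a loop at time $t$ as follows.

- In Case 1, join $s_1^-,s_1^+,s_2^+,s_2^-,s_1^-$ in this order by paths in $Z_1(t)$, $W^+(t)$, $Z_2(t)$, $W^-(t)$.
- In Case 2, join $s_1^-$ to $s_2^-$ in $Z_1(t)$ and return in $W^-(t)$.

These discs miss $\overline{B(3\Lambda,t)}$. So the winding number of the loop about the origin does not depend on the chosen paths, and it is locally constant in $t$. At $t=0$ it is $\pm1$, as one sees in the $w$-plane.

Consequently each of the two halves of $\Gamma_t$ issuing from a point of $\Gamma_t\cap B(3\Lambda,t)$ meets the loop. It cannot do so in $W^\pm(t)$, so it meets $\bigcup Z_i(t)$. Lemma 4 shows that the point lies in $N(t)$. The same argument applies to $\tilde\Gamma_t$, which proves (5).

**Step 4: the area of $N(t)$ near the origin.** The disc $B(\Lambda,t)$ contains the point $\gamma(0,t)\in N(t)$, and it contains $Y^-(t)$, which is disjoint from $N(t)$. So $\partial N(t)$ meets $\{\rho<\Lambda\}$. It also meets $\{\rho>3\Lambda\}$, since $N(t)$ is bounded and contains $Z_1(t)$.

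Let $Q_i$ be the component of $N(t)\cap\{\rho>2\Lambda\}$ containing $Z_i(t)$. Since $\overline{K_i}$ is a connected subset of $N\cap\{\rho(\cdot,0)>3\Lambda\}$, Proposition 6(O) gives
$$|Q_i|\ge|\overline{K_i}|-\pi t-24\pi T^2/\Lambda.$$

In Case 1 we check that $Q_1\ne Q_2$ for $t>0$. Apply Step 3 to the first and last points of $\Gamma_t$ in $\overline{B(2\Lambda,t)}$. This gives an arc of $\Gamma_t$ that lies in $N(t)$, has both ends in $Q_1\cup Q_2$, and contains $\Gamma_t\cap B(2\Lambda,t)$.

If $Q_1=Q_2$, close this arc by a path in $Q_1$. The resulting loop lies in the disc $N(t)$, so it has winding number zero about any points $y^\pm\in Y^\pm(t)$. But the loop coincides with $\Gamma_t$ inside $B(2\Lambda,t)$. A generic segment from $y^-$ to $y^+$ therefore crosses it an odd number of times, which is a contradiction.

Now subtract the areas $|Q_i|$ from $|N(t)|=|N|-2\pi t$. With $C=1+48\pi T^2$ we get
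$$|N(t)\cap B(2\Lambda,t)|\le\begin{cases}C/\Lambda&\text{in Case 1},\\ A-\pi t+C/\Lambda&\text{in Case 2}.\end{cases}\tag{6}$$

**Step 5: conclusion.** Let $t>0$ and $x\in B(\Lambda,t)\setminus\overline{N(t)}$. Lemma 5, with $c=2\Lambda$, joins $(x,t)$ to a point $(x',0)$ with $x'\in B(2\Lambda,0)\setminus\overline N$. By (5) the path misses both flows. So $x$ lies on the same side of $\Gamma_t$, and of $\tilde\Gamma_t$, as $x'$ does of $\Gamma_0$.

In Case 1, inequality (6) now gives
$$|(\Omega_t^+\triangle\tilde\Omega_t^+)\cap B(\Lambda,t)|\le C/\Lambda.$$
Letting $\Lambda\to\infty$ shows that $\Omega_t^+$ and $\tilde\Omega_t^+$ agree almost everywhere.

In Case 2 we have $x'\in\Omega_0^-$, because $\overline{\Omega_0^+}\cap B(2\Lambda,0)\subset X$. So $(\Omega_t^+\cup\tilde\Omega_t^+)\cap B(\Lambda,t)\subset\overline{N(t)}$. Letting $\Lambda\to\infty$ in (6) gives
$$|\Omega_t^+\cup\tilde\Omega_t^+|\le A-\pi t.$$
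By (4), both sets have area exactly $A-\pi t$, and they agree almost everywhere.

Smooth domains that agree almost everywhere are equal, so $\Gamma_t=\tilde\Gamma_t$. The area law for sides of infinite area is (4). ∎

## 5. Local regularity from continuous data

In this section $\gamma^j$ are proper flows on $[0,T_j]$, with $T_j\le T$, whose initial curves converge to a proper curve $\gamma_0$. No curve is assumed to be null. All constants are independent of $j$.

Lemma 4, applied with round discs, gives for each $R$ an $R'$, independent of $t$, such that
$$\text{any two points of }\Gamma_t^j\cap B_R\text{ are joined by an arc of }\Gamma^j_t\text{ lying in }B_{R'}.\tag{7}$$

**Proposition 7 (Three-point estimate).** *For all $R,t_1>0$ there is $\mu>0$ such that*
$$|\gamma^j(w,t)-\gamma^j(v,t)|\ge\mu\min\{1,|\gamma^j(u,t)-\gamma^j(v,t)|\}$$
*whenever $t\ge t_1$, $v\le u\le w$ and $\gamma^j(v,t)\in B_R$.*

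*Proof.* Write $x,z,y$ for the points with parameters $v,u,w$. Put
$$d=|y-x|,\qquad D=|z-x|,\qquad k=\frac D{1+D},\qquad c_0=\tfrac12e^{-26T},\qquad\beta=\frac{c_0}8.$$
Fix a smooth function $p\ge0$ on $\mathbb R^2$ that vanishes on $B_R$, tends to infinity at infinity, and satisfies $|\nabla p|,|\nabla^2p|\le1$. Define
$$g=e^{-13t}k,\qquad q=\beta\big(p(x)+(t_1-t)_+\big),\qquad G=\frac{(g-q)_+^2}{g},$$
with $G=0$ where $g=0$. Then $0\le G\le g\le\min\{1,D\}$. If $x\in B_R$ and $t\ge t_1$, then $G=g\ge\frac12e^{-13T}\min\{1,D\}$. So it suffices to prove, for some small $\mu<1/2$, that
$$d>\mu G\qquad\text{whenever }v\le u\le w,\ v<w.\tag{8}$$

At $t=0$, the condition $G>0$ forces $p(x)<1/\beta$ and $D>\beta t_1$. The initial curves, together with their limit, form a compact family of proper injective maps. So $d$ has a positive lower bound on such triples, and (8) holds initially for small $\mu$.

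The set where (8) fails is bounded, by properness. It also stays away from $\{v=w\}$. Indeed, $D\le2d$ on short arcs at positive times, and $G=0$ on short arcs near $t=0$. So if (8) fails, there is a first time $t>0$ and a triple at which $d=\mu G>0$. There $v<u<w$, because $u=v$ would give $G=0$ and $u=w$ would give $G\le d$.

Near the three points use parametrisations that move normally and are by arclength at this time. Set $\theta=1-q/g\in(0,1]$, and let $e=(y-x)/d$, with unit normal $n$. Then
$$G=g\theta^2,\qquad G_g=2\theta-\theta^2\in[\theta,2\theta],\qquad G_q=-2\theta.$$
The first derivatives of $d-\mu G$ in $u,w,v$ vanish. This gives, respectively,
$$\tau_z\perp z-x,\qquad\tau_y\perp e,\qquad|\langle\tau_x,e\rangle|=\mu|G_v|\le4\mu\theta.$$

Let $\mathcal L=\partial_u^2+(\partial_v\pm\partial_w)^2$, and let $\partial_t$ be the left derivative. The curvature terms in $(\partial_t-\mathcal L)d$ cancel. For the appropriate sign we obtain
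$$(\partial_t-\mathcal L)d=-\frac{(1-|\langle\tau_x,n\rangle|)^2}{d}\ge-\frac{\langle\tau_x,e\rangle^4}{d}\ge-\frac{256\mu^3\theta}{g}.$$

As a function of $z-x$, the Hessian of $k$ has radial eigenvalue at least $-2$ and tangential eigenvalue $(1-k)^3/k$. Since $\tau_z\perp z-x$,
$$(\partial_t-\mathcal L)g\le-e^{-13t}\Big(13k+\frac{(1-k)^3}k-2\Big)\le-e^{-13t}\,\frac{13k^2-5k+1}{k}\le-\frac{c_0}g.$$
Also $(\partial_t-\mathcal L)q\ge-2\beta$. The function $G$ is jointly convex in $(g,q)$, and $g\le1$, so
$$(\partial_t-\mathcal L)G\le-\frac{c_0\theta}g+4\beta\theta\le-\frac{c_0\theta}{2g}.$$
Altogether,
$$(\partial_t-\mathcal L)(d-\mu G)\ge\frac{\mu\theta}g\Big(\frac{c_0}2-256\mu^2\Big),$$
which is positive for small $\mu$. This is impossible at a first zero. ∎

Wherever the curvature is bounded, Proposition 7 shows that nearby points are joined by short, nearly straight arcs. The curve is then a single graph in balls of a definite radius.

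**Proposition 8.** *For all $R,t_1>0$, the curvature of $\Gamma_t^j\cap B_R$ is bounded uniformly in $j$ and in $t\ge t_1$.*

*Proof.* Suppose not. Rescale parabolically about points maximising $|\kappa|\min\{2R-|x|,\sqrt{t-t_1/2}\}$. By Proposition 7 and the remark after it, a subsequence converges smoothly to a flow of proper curves $\Sigma_t$, $t\le0$, with $|\kappa|\le2$ and $|\kappa(0,0)|=1$. With $M=1/\mu$, all ordered triples $x,z,y$ on $\Sigma_t$ satisfy
$$|z-x|\le M|y-x|.\tag{9}$$

*A length bound.* Consider any smooth flow satisfying (9) on the time interval $[0,\frac14]$. Put $\psi=(1-\rho)_+$, $\phi=\psi^3$ and $L(t)=\int\phi\,ds$. Then
$$-L'=\int(\kappa^2\phi+6\psi\psi_s^2)\,ds.$$

The arc between the first and last points in $\overline{B_1}$ lies in $\overline{B_{1+2M}}$. For $\varepsilon\le1$, subdivide it at points $x_i$, where $x_{i+1}$ is the first point after $x_i$ at distance $\varepsilon$ from $x_i$. By (9) these points are $\varepsilon/M$-separated. So there are at most $C\varepsilon^{-2}$ subarcs, with $C=C(M)$.

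Integrate $\partial_s(\phi\langle x-x_i,\tau\rangle)$ over each subarc and sum. With Young's inequality this gives
$$L\le\frac C\varepsilon+\varepsilon\int(\phi|\kappa|+|\phi_s|)\,ds\le\frac C\varepsilon+\frac L2-\frac32\varepsilon^2L'.$$
When $L\ge4C$, the choice $\varepsilon=4C/L$ gives $L'\le-L^3/(96C^2)$. Hence $L(\frac14)$ is bounded in terms of $M$ alone, and so is the length in $B_{1/2}$ at time $\frac14$.

By translation and scaling, $\Sigma_t$ has length at most $C'r$ in every ball of radius $r$. Together with (9), this shows that arclength on $\Sigma_t$ is at most $C'M$ times chord length.

*Blow-down.* By Huisken's formula,
$$\Theta(t)=\int_{\Sigma_t}(4\pi|t|)^{-1/2}e^{-|x|^2/4|t|}\,ds$$
is nonincreasing. It is bounded, and it tends to $1$ as $t\uparrow0$. The formula also gives times $t_i\to-\infty$ such that
$$\int|\vec\kappa+x^\perp/2|^2e^{-|x|^2/4}\,ds\to0\quad\text{on the curves }|t_i|^{-1/2}\Sigma_{t_i}.$$

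These curves meet a fixed ball, since $\Theta\ge1$, and they obey the chord-arc bound. Their arclength parametrisations therefore subconverge in $C^1_{\rm loc}$ to a proper curve solving $\vec\kappa=-x^\perp/2$.

On such a curve $\kappa e^{-|x|^2/4}$ is constant and $|\kappa|\le|x|/2$. As the curve is unbounded, it is a straight line through the origin. Dominated convergence gives $\Theta(t_i)\to1$, so $\Theta\equiv1$. Then each $|t|^{-1/2}\Sigma_t$ solves the same equation and is straight. This contradicts $|\kappa(0,0)|=1$. ∎

**Proposition 9 (Compactness).** *Suppose $T_j=T<A(\gamma_0)/2\pi$. Then there are a subsequence and a proper flow $\gamma$ on $[0,T]$, with $\gamma(\cdot,0)=\gamma_0$, such that $\Gamma^j_t\to\Gamma_t$ locally smoothly and with multiplicity one for $t>0$. For each $t>0$, suitable reparametrisations of $\gamma^j(\cdot,t)$ converge to $\gamma(\cdot,t)$ as proper curves.*

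*Proof.* Choose large discs compactly contained in the two sides of $\gamma_0$. For large $j$, the curve $\Gamma_t^j$ separates their flows, so it meets a fixed ball.

Propositions 7 and 8 give a subsequential smooth limit $\Gamma_t$, $0<t\le T$, of multiplicity one. By (7) and the resulting local length bounds, arclength parametrisations based in the fixed ball converge as proper curves. So each $\Gamma_t$ is a single oriented proper curve, and it satisfies (7).

The set $\mathcal M=\bigcup_{0\le t\le T}\Gamma_t\times\{t\}$ is closed, because $\Gamma_t$ lies within $\sqrt{2t}$ of $\Gamma_0$. Every point of $\Gamma_0$ is a limit of points of $\Gamma_t$ as $t\downarrow0$, as one sees by flowing small nearby discs on its two sides. It remains to parametrise $\mathcal M$.

Choose $t_j\downarrow0$ with $\gamma^j(\cdot,t_j)\to\gamma_0$. Choose $L_j\ge j$ such that $|\gamma^j|\ge j$ for $|u|\ge L_j$. On $[-L_j,L_j]\times[t_j,T]$, solve $(\partial_t-\partial_s^2)\sigma^j=0$ with initial and boundary values $\arctan u$. By the maximum principle, $|\sigma^j|\le\pi/2$ and $\sigma^j$ is nondecreasing in $u$.

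Given $u_0$ and $\varepsilon>0$, there is $C$ such that, for large $j$,
$$|\sigma^j-\arctan u_0|\le\varepsilon+C\big(|x-\gamma_0(u_0)|^2+2t\big).$$
This holds on the parabolic boundary because $\gamma_0$ is proper and injective. It then holds everywhere, because the right side solves the heat equation.

A subsequence of $\sigma^j$ converges to a solution $\sigma$ of the heat equation on $\Gamma_t$, $t>0$, with $\sigma_s\ge0$. By the last inequality, $\sigma$ extends continuously to $\mathcal M$ with $\sigma(\gamma_0(u),0)=\arctan u$. The strong maximum principle gives $|\sigma|<\pi/2$.

For $t>0$, let $s$ be signed arclength from a smoothly varying base point on $\Gamma_t$. Choose a smooth function $\eta(t)>0$ with $\eta(t)|s|\le t$ on $\Gamma_t\cap B_{1/t}$. Put $h=\tan\sigma+\eta(t)s$ for $t>0$, and $h=\tan\sigma$ for $t=0$.

Then $(h,t):\mathcal M\to\mathbb R\times[0,T]$ is a continuous bijection, and a diffeomorphism for $t>0$. Its inverse defines $\gamma$, which is proper because $\mathcal M$ is closed and $h$ is continuous.

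Finally, let $(u,t)\to(u_0,0)$. The point $\gamma(u,t)$ lies between points of $\Gamma_t$ that converge to $\gamma_0(u_0\pm1)$. By (7) it stays bounded. Any limit point has $h=u_0$, so it equals $\gamma_0(u_0)$. Thus $\gamma$ is continuous. ∎

## 6. Proofs of Theorem 2 and Corollary 3

Map the upper half-plane conformally onto $\Omega_0^\pm$, with $\infty\mapsto\infty$. By Carathéodory's theorem, the images of $\mathbb R+i/j$, suitably parametrised, converge to $\gamma_0$.

Follow each of these curves from $u=0$ in both directions until it first meets $\partial B_j$, and then continue radially. For large $j$ this gives proper curves $\gamma_0^{j,\pm}\to\gamma_0$ with radial ends, whose flows $\gamma^{j,\pm}$ exist for all time. Inside any fixed ball, the truncation changes nothing once $j$ is large.

**(a)** For any $T<A/2\pi$, Proposition 9 gives subsequential limits $\gamma^\pm$. These are proper flows on $[0,T]$ starting from $\gamma_0$.

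Suppose some compact arc $K\subset\Gamma_0\cap B_R$ has area $m>0$. For large $j$, the arc lies to the right of $\gamma_0^{j,+}$ and to the left of $\gamma_0^{j,-}$. So does the closure of some disc $D_j$ with $K\subset D_j\Subset B_R$.

Let $D_j$ flow. At time $t$, the part of $B_R$ lying to the right of $\gamma^{j,+}$ and to the left of $\gamma^{j,-}$ then has area at least $m-2\pi t$. The same holds for the limits $\gamma^+$ and $\gamma^-$.

The left sides of these two flows both contain the flow of a fixed large disc in $\Omega_0^+$. If their images agreed at time $t$, their left sides would therefore agree. Hence the images differ for $0<t<\min\{T,m/2\pi\}$.

**(b)** Two proper flows with the same oriented images on an overlap of positive times can be glued, by interpolating linearly between the change of parameter and the identity. So (a) and Theorem 1 give a maximal flow on some interval $[0,T_*)$, with $A(\gamma(\cdot,t))=A-\pi t$. In particular $T_*\le A/\pi$.

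If $T_*<A/\pi$, the construction in (a) restarts the flow from every $t<T_*$ for a length of time independent of $t$. This contradicts maximality.

Suppose $A<\infty$. The constants in Propositions 7 and 8 are uniform as $t\uparrow A/\pi$. A point of $\Gamma_t$ in $B_R$ therefore forces both sides to have area at least some $c(R)>0$. Since $A-\pi t\to0$, the curve eventually leaves $B_R$.

**(c)** Any compact subset of $\Omega_0^\pm$ lies in the corresponding side of $\gamma_0^j$ for large $j$. Hence $\liminf A(\gamma_0^j)\ge A$.

By Proposition 9 and Theorem 1, the whole sequence of flows converges on $(0,T]$ for every $T<A/2\pi$. The last assertion of Proposition 9 lets us repeat the argument from time $T$. Each repetition covers any fraction less than one half of the remaining lifespan, so we exhaust $(0,A/\pi)$.

**(d)** For large $j$, the curves $\gamma_0^{j,+}$ and $\tilde\gamma_0^{j,-}$ are disjoint, their left sides are nested, and they end in four distinct rays. Their flows stay within $\sqrt{2t}$ of the initial curves. On a bounded time interval they could therefore meet only in a compact set, and the strong maximum principle keeps them disjoint. Pass to the limit using (c). ∎

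**Proof of Corollary 3.** Truncate $\gamma_0$ itself at $\partial B_j$, continue radially, and round off the two corners. Radial rays sweep no area. With sufficiently small roundings, the swept areas of the resulting curve lie between $\mathcal A_--1/j$ and $\mathcal A_++1/j$.

For flows with initially radial ends that are smooth down to $t=0$, [ST2, Theorem 1.7] states that $\mathcal A-t\Psi$ obeys the initial bounds of $\mathcal A$. By Theorem 2(c) and (7), the inequality passes to the limit flow. By Theorem 1, this is the only proper flow from $\gamma_0$. ∎
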